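\documentclass[11pt,letterpaper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[ruled,vlined,linesnumbered]{algorithm2e}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bigO}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\opt}{\textsc{Opt}}
\newcommand{\Block}{\textsc{Block}}
\newcommand{\Scout}{\textsc{Scout}}
\newcommand{\Track}{\textsc{Track}}
\newcommand{\Extract}{\textsc{Extract}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{question}[theorem]{Question}

\title{Polylogarithmic Online Navigation among Rectangular Obstacles}
\author{Claude}
\date{Autonomous unpublished manuscript}

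\begin{document}
\maketitle

\begin{abstract}
We study the wall problem, in which an agent must reach a line at distance $n$ in a plane containing unknown axis-parallel rectangular obstacles.
The agent learns about an obstacle only by touching it.
The deterministic competitive ratio has been known to be $\Theta(\sqrt n)$ since 1991.
For randomized algorithms, the best guarantee has been $\bigO(n^{4/9}\log n)$ since 1996, and it was open whether a polynomial ratio is unavoidable.

We show that it is not, by giving a randomized algorithm with a polylogarithmic competitive ratio.
Consequently, the randomized competitive ratio of the wall problem is $(\log n)^{\Theta(1)}$.
The algorithm is a hierarchy of online learners, each of which revisits parts of its own walk to test what it could have done instead.
\end{abstract}

\section{Introduction}

An agent in an unknown environment faces one of two basic tasks: to explore all of it, or to navigate to a given destination.
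The competitive analysis of both began around 1990.
For the exploration of weighted graphs~\cite{KP94}, the long-standing logarithmic guarantee was recently improved by Balig\'acs~\cite{Bal26} and Klimm~\cite{Kli26}, and then replaced by a constant by Balig\'acs, Coester, and Zbysi\'nski~\cite{BCZ26}.
For the classical navigation problem of Papadimitriou and Yannakakis~\cite{PY91} and Blum, Raghavan, and Schieber~\cite{BRS97}, an exponential gap between the upper and lower bounds has remained.
This gap is our subject.

Formally, a \emph{scene} is a family of pairwise disjoint open axis-parallel rectangles in the plane, called \emph{obstacles}, each of width and height at least~$1$.
The agent is a point that moves in their complement, so it can pass between two obstacles that touch.
In the \emph{wall problem}, it starts at the origin and must reach some point of the \emph{wall}, the vertical line at abscissa $n\ge2$.
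The agent knows $n$ and its own position, but not the scene.
It notices an obstacle upon touching it and can follow its boundary.
Let $\opt$ be the length of a shortest obstacle-free path from the origin to the wall.
A randomized algorithm is \emph{$\rho$-competitive} if, in every fixed scene, the expected length of its walk is at most $\rho\cdot\opt$.

Every deterministic algorithm has competitive ratio $\Omega(\sqrt n)$~\cite{PY91}, and the sweep algorithm of~\cite{BRS97} matches this bound.
Answering a question from~\cite{BRS97}, Berman, Blum, Fiat, Karloff, Ros\'en, and Saks~\cite{BBFKRS96} showed in 1996 that randomization helps, by achieving a ratio of $\bigO(n^{4/9}\log n)$.
To our knowledge, this bound has not been improved since.
In the other direction, Karloff, Rabani, and Ravid~\cite{KRR94} proved a lower bound of $\Omega(\log\log n)$, which the method of Blum, Karloff, Rabani, and Saks~\cite{BKRS00} raises to $\Omega(\log n/\log\log n)$.
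This leaves the following question.

\begin{question}\label{q:main}
Does the wall problem admit a randomized algorithm with a polylogarithmic, or at least subpolynomial, competitive ratio?
\end{question}

The difficulty lies in the cost of information.
If all obstacles have unit width and are arranged in columns, the problem resembles a metrical task system on a line, with the abscissa playing the role of time.
Task systems admit polylogarithmic ratios~\cite{BBBT97,BCLL21}, but these algorithms see the cost of every state at every time.
Our agent sees only its own position, and inspecting a single column can cost as much as the entire optimal path.
We show that this handicap costs only a polylogarithmic factor.

\begin{theorem}\label{thm:main}
There is a randomized algorithm for the wall problem whose competitive ratio is $\bigO(\log^{C}n)$ for an absolute constant $C$.
\end{theorem}

This answers Question~\ref{q:main} and, together with the lower bound, shows that the randomized competitive ratio is $(\log n)^{\Theta(1)}$.
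The guarantee does not depend on $\opt$ or on the sizes of the obstacles.
Our proof gives $C=154$.
We have made no attempt to optimize the exponent, and its correct value remains open.

\paragraph*{Further related work.}
When the destination is a point, the usual approach is to follow a wall algorithm by an algorithm for the \emph{room problem}~\cite{BRS97,BC00}.
The latter has deterministic competitive ratio $\Theta(\log n)$~\cite{BBFY94}, so the wall has been the bottleneck, and it is the only destination we treat here.
Blum and Chalasani~\cite{BC00} showed that an agent making $k\le n$ trips can achieve an average ratio of $\bigO(\sqrt{n/k})$.
Berman and Karpinski~\cite{BK94} gave a randomized ratio of $\bigO(n^{3/4})$ for general convex obstacles.
In layered graph traversal, also introduced in~\cite{PY91}, each layer is revealed in full, and randomization gives an exponential improvement there as well~\cite{BCR22}.

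We borrow several tools.
The random hierarchical decomposition goes back to Bartal~\cite{Bar96}.
The strategy of losing only a factor $1+\bigO(1/\log n)$ on each of its levels is that of Bartal, Blum, Burch, and Tomkins~\cite{BBBT97}.
Our basic learner is exponential weights~\cite{CL06}, fed with randomly placed exploration rounds as in~\cite{AK08,CLS05}.
The counting argument in Lemma~\ref{lem:short} is of the type used in Occam's razor bounds~\cite{BEHW87}.
Bandit problems with movement costs~\cite{KLM17} and learners whose arms are themselves learners~\cite{ALNS17} are related in spirit, but we use no results about them.

\paragraph*{Outline.}
In Section~\ref{sec:algorithm}, we define the algorithm, given an estimate $L$ of $\opt$.
In Section~\ref{sec:analysis}, we show that it reaches the wall at expected cost $L\cdot(\log n)^{\bigO(1)}$ whenever $L\ge\opt$.
For completeness, we end that section with a short proof of the lower bound.
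In Section~\ref{sec:doubling}, we remove the need for the estimate and deduce Theorem~\ref{thm:main}.

\section{The algorithm}\label{sec:algorithm}

We first replace the geometry by a discrete notion of a step.
The algorithm and its analysis use the scene only through Lemma~\ref{lem:steps}.

\subsection{Preliminaries and notation}

After scaling by $\lceil 2n\rceil/n$, we may assume that $n$ is an integer and that all obstacles have width at least~$2$.
Fix $L\ge n$ and let $\gamma:=L/n$.
For $y\in\Z$, \emph{row} $y$ is the horizontal line at height $\gamma y$.
The \emph{column} of a point is its abscissa rounded down.

\begin{lemma}\label{lem:steps}
There is a set of \emph{states}, where a state $z$ determines a position of the agent, its column $x(z)\in\{0,\dots,n\}$, and a row $y(z)\in\Z$.
The initial state has column and row~$0$.
For every state $z$ and row $y$, the agent can perform a deterministic walk of length $\bigO(\gamma)$, the \emph{step from $z$ toward $y$}, which ends in a state $z'$.
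The following properties hold.
\begin{enumerate}[label=\alph*)]
\item We have $x(z')\ge x(z)$, and $y(z')$ lies weakly between $y(z)$ and $y$. If $x(z)=n$, then $z'=z$.
\item Any $Y$ consecutive rows contain $\bigO(Yn^2)$ states.
\item If $L\ge\opt$, there are integers $\pi_0,\dots,\pi_{n-1}\in[-n,n]$ with $\sum_x|\pi_{x+1}-\pi_x|\le2n$ such that every step with $x(z')=x(z)<n$ satisfies
\[
|y(z')-y|<|y(z)-y|\qquad\text{or}\qquad y(z)=y\ne\pi_{x(z)}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
An \emph{anchor} is an obstacle-free point on a row, with abscissa in $[0,n)$, whose abscissa is an integer or from which an obstacle prevents moving right.
Each row has at most $2n$ anchors.
Three \emph{legs} start at an anchor in column $x$.

The \emph{up leg} moves up whenever possible, and right otherwise, until it reaches the next row.
It then moves right until it is at an anchor.
The \emph{down leg} is symmetric.
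The \emph{forward leg} moves right to abscissa $x+1$.
If an obstacle stops it earlier, it searches the left side of that obstacle for a corner at distance at most $\gamma/2$ from the row, first upward and then downward.
If it finds one, it goes around the obstacle on that side, returns to the row, and moves right until it is at an anchor.
Otherwise, it returns to the row and ends there, and we say that it \emph{fails}.
A forward leg that does not fail increases the column.

All legs are cut off at the wall.
They never move left and have vertical length at most $2\gamma$.
We divide each leg into \emph{pieces} at the moments when the column increases, so that every piece has length $\bigO(\gamma)$.
The states are the anchors and the other endpoints of pieces.
A state of the latter kind records its leg, and its row is the row for which that leg is heading.
A step toward $y$ consists of doing the following twice, unless the wall has been reached.
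If a leg is unfinished, walk its next piece.
Otherwise, walk the first piece of the up, down, or forward leg, according to whether $y$ is above, below, or equal to the current row.
Properties a) and b) follow.

For c), let $(x+1,h_x)$ be the first point of abscissa $x+1$ on a fixed shortest path, and let $\pi_x$ be an integer nearest to $h_x/\gamma$.
Then $|\pi_x|\le n$ and $\sum_x|\pi_{x+1}-\pi_x|\le\opt/\gamma+n\le2n$.
If a step stays in column $x<n$, its second piece is a complete leg.
So either the row gets closer to $y$, or $y(z)=y$ and a forward leg fails.
In the latter case, the obstacle has its left side at an abscissa in $[x,x+1)$ and has width at least $2$.
It therefore contains $\{x+1\}\times[\gamma y-\gamma/2,\gamma y+\gamma/2]$, and hence $y\ne\pi_x$.
\end{proof}

From now on, we measure cost in steps.
The agent can return to an earlier state by \emph{retracing} its steps, at the same cost.
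It may stop as soon as it touches the wall, but in the analysis we let it continue, which only overestimates its cost.

\paragraph*{Parameters and strips.}
Let $\lambda:=\max\{\lambda_0,\lceil\log_2 n\rceil\}$, where $\lambda_0$ is a sufficiently large absolute integer constant, and set
\[
\eps:=1/\lambda,\qquad B:=Q:=\lambda,\qquad T:=\lambda^3,\qquad k:=\lambda^{18},\qquad M:=\lambda^{23},\qquad K:=\lambda^{35}.
\]
Let $d$ be the least integer with $K^d\ge4n+2$.
Since $d=\bigO(\lambda/\log\lambda)$, we may assume that $d\le\lambda/152$.
Draw a \emph{shift} $\sigma$ uniformly from $\{0,\dots,K^{d-1}-1\}$.
The \emph{root} consists of the $K^d$ consecutive rows starting at $-n-\sigma$, and it contains $[-n,n]\cap\Z$.
It is the only \emph{strip} of level $d$.
Each strip of level $j\ge1$ is divided into $K$ \emph{children}, which are strips of level $j-1$ consisting of $K^{j-1}$ consecutive rows.
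We write $p_j:=\lambda K^{j+2}$.

\paragraph*{Routines and tests.}
A \emph{routine} is a randomized procedure that can be started in any state and whose behavior depends only on that state, the scene, and its own random string.
An execution is called a \emph{run}.
Our routines retrace steps only within \emph{excursions}, which end in the state where they began.
The steps outside excursions form the \emph{trail} of the run.
In particular, a run never ends in a smaller column than it started in.
A routine has \emph{price} $p$ if it always uses at most $p$ steps, including excursions.

An \emph{interval} is a pair $I=(z,x')$ of a state and a column $x'\ge x(z)$.
A \emph{test} of a routine on $I$ is the excursion from $z$ that runs the routine $B$ times consecutively and then retraces these trails.
A run of the test is \emph{counted} if it ends in a column at most $x'$.
If a routine is tested once on each of $T$ intervals, its \emph{score} is $2/(TB)$ times the total number of counted runs.
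The routine \emph{wins} on these intervals if its score is less than $1-6\eps$.
Thus, a winning routine needs noticeably fewer than $B/2$ runs to cross an average interval.

\subsection{Algorithm definition}

The basic building block is Algorithm~\ref{alg:block}.
It combines a list of routines, called \emph{arms}, into a single routine.
It advances in \emph{rounds}, which are grouped into $T$ \emph{batches}.
In one random round of each batch, it tests all arms.
We call $I_1,\dots,I_T$ the \emph{intervals of the block}, and a routine that wins on them \emph{wins the block}.

\begin{algorithm}[ht]
\caption{$\Block(\cA,\Lambda)$}\label{alg:block}
\small
\KwIn{a list $\cA$ of $N\le\lambda^{40}$ routines of price $p$; a number $\Lambda\ge\lambda^5Np$}
$R\gets\lfloor 2\Lambda/((1+5\eps)pTB)\rfloor$\;
draw $G_{i,r}\in\{1,\dots,B\}$ for $i\le T$, $r\le R$ independently and uniformly, conditioned on their sum being at most $RT(B+1)/2$\;
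\For{$i=1,\dots,T$}{
  let $P_i$ be the distribution on $\cA$ with $P_i(a)\propto\exp\bigl(-\eps\sum_{i'<i}c_{i'}(a)/B\bigr)$\;
  draw $r_i\in\{1,\dots,R\}$ uniformly\;
  \For{$r=1,\dots,R$}{
    \lIf{$r=r_i$}{walk a test of every arm from the current state}
    draw $a\sim P_i$ and run it $G_{i,r}$ times \tcp*{round $r$ of batch $i$}
  }
  $I_i\gets$ (start state of round $r_i$, end column of round $r_i$)\;
  $c_i(a)\gets$ number of counted runs in the test of $a$ on $I_i$, for each $a\in\cA$\;
}
\end{algorithm}

Since $R\ge\lambda N$, the tests use at most $2pBNT\le4\eps\cdot pRTB/2$ steps.
The rounds use at most $(1+\eps)pRTB/2$ steps.
Hence, $\Block(\cA,\Lambda)$ has price $\Lambda$.
As $R\ge\lambda$, we also have
\begin{equation}\label{eq:R}
pRTB/2\ge(1-6\eps)\Lambda.
\end{equation}

For every strip $v$, we now define two routines $\Scout_v$ and $\Track_v$ (Algorithm~\ref{alg:advance}) and an excursion $\Extract_v$ (Algorithm~\ref{alg:extract}).
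The intuition is as follows.
As long as $\pi$ stays in $v$, the routine $\Track_v$ should advance at a cost that we can charge to $\pi$.
The routine $\Scout_v$ is cheaper because it uses only a random sample of the children, so it may well miss $\pi$.
After a run of $\Scout_v$, the excursion $\Extract_v$ goes back along the trail and compares \emph{all} children with what that run achieved.
Only a few can do better, since otherwise one of them would have been sampled.
On the other hand, if the run advanced too slowly, the child containing $\pi$ is likely to be among these few.
The excursion returns a new routine, called a \emph{bundle}, that tracks just these children.

\begin{algorithm}[ht]
\caption{$\Scout_v$ and $\Track_v$, for a strip $v$ of level $j$}\label{alg:advance}
\small
$\Pi\gets p_j$ for $\Scout_v$, and $\Pi\gets\lambda^{12}p_j$ for $\Track_v$\;
take $2K^{j+2}$ steps toward the lowest row of $v$ \tcp*{the approach}
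\lIf{$j=0$}{\Return}
$U\gets$ the set obtained from $M$ independent uniform draws of a child of $v$ for $\Scout_v$, and the set of all children for $\Track_v$\;
$\cA\gets(\Scout_u)_{u\in U}$\;
\For{$q=1,\dots,Q$}{
  run $\Block(\cA,(1-3\eps)\Pi/Q)$, calling $\Extract_u$ after each run in each test of an arm $\Scout_u$ \tcp*{block $q$}
  append all bundles returned by these calls to $\cA$\;
}
\end{algorithm}

\begin{algorithm}[ht]
\caption{$\Extract_v$, called at the end of a run of $\Scout_v$, for $v$ of level $j$}\label{alg:extract}
\small
\lIf{$j=0$}{\Return the routine that does nothing}
draw $q\in\{1,\dots,Q\}$ uniformly, and set $S\gets\emptyset$\;
\ForEach{child $u$ of $v$}{
  test $\Scout_u$ on the intervals of block $q$\;
  \eIf{$\Scout_u$ wins block $q$}{add $u$ to $S$\;}{
    pick one of the counted runs uniformly, and call $\Extract_u$ at its end\;
    test the returned bundle on the intervals of blocks $q+1,\dots,Q$\;
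    \lIf{the bundle wins one of these blocks}{add $u$ to $S$}
  }
}
\lIf{$1\le|S|\le k$}{\Return the routine $\Block((\Track_u)_{u\in S},p_j)$}
\Return the routine that does nothing\;
\end{algorithm}

We call $S$ the \emph{shortlist}, and we say that a bundle \emph{contains} $\Track_u$ if this is one of its arms.
\textbf{The algorithm with estimate $L$} draws the shift and then runs $\Track_{\mathrm{root}}$ repeatedly until it reaches the wall.
All of its states have their rows in the root.

\paragraph*{Random strings.}
Let $I_{q,i}$ denote the $i$-th interval of block $q$ in Algorithm~\ref{alg:advance}.
For \emph{every} child $u$ of $v$, whether or not it lies in $U$, the random string of the run provides a separate independent string for
\begin{itemize}[nosep]
\item the test of $\Scout_u$ on $I_{q,i}$, for all $q$ and $i$,
\item the call to $\Extract_u$ after each run of each such test, and
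\item the test of each resulting bundle on $I_{q',i'}$, for all $q'>q$ and $i'$.
\end{itemize}
We call these the \emph{test strings}.
They are independent of $U$ and of all randomness used for the rounds.
The excursion $\Extract_v$ uses the same test strings, so its only fresh choices are $q$ and the counted runs it picks.
In particular, each of the listed tests and calls has a well-defined outcome, even if the agent never performs it.

\begin{observation}\label{obs:price}
Let $v$ be a strip of level $j$.
Then $\Scout_v$ and every bundle returned by $\Extract_v$ have price $p_j$, and $\Track_v$ has price $\lambda^{12}p_j$.
Moreover, $\Extract_v$ can be carried out with at most $3j\lambda^5p_j\le\lambda^6p_j$ steps.
All calls to $\Block$ satisfy its input condition.
\end{observation}

\begin{proof}
We use induction on $j$, the case $j=0$ being clear.
Since $p_j=Kp_{j-1}$ and $K=\lambda^{12}M$, both versions of Algorithm~\ref{alg:advance} satisfy $\Pi\ge\lambda^{12}|U|p_{j-1}$.
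Each block has at most $|U|(1+(Q-1)TB)\le\lambda^5|U|$ arms of price $p_{j-1}$, so the input condition holds.
The approach takes at most $2\eps\Pi$ steps and the blocks at most $(1-3\eps)\Pi$.
The $\lambda^5|U|$ calls to $\Extract$ add at most $\lambda^{11}|U|p_{j-1}\le\eps\Pi$ steps.
Thus, the price is $\Pi$.
For a bundle, the input condition holds because $\lambda^5k\cdot\lambda^{12}p_{j-1}=p_j$.

To carry out $\Extract_v$, the agent walks the trail of the run backward and then forward again.
On the way back, it tests all $\Scout_u$ on block $q$.
On the way forward, it repeats at most one of these tests per child $u$, with the same string, in order to call $\Extract_u$ at the end of the chosen run.
It then tests the bundles on the later blocks.
This makes at most $QT+1$ tests per child.
Apart from the recursive calls, the number of steps is at most
\[
2p_j+K(QT+1)\cdot2Bp_{j-1}\le3\lambda^5p_j.
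\]
The at most $K$ recursive calls add at most $K\cdot3(j-1)\lambda^5p_{j-1}=3(j-1)\lambda^5p_j$ steps.
\end{proof}

\paragraph*{Comparison to other hierarchical algorithms.}
In hierarchical depth-first search, the costs of the levels add up, so it pays to trade the number of levels against the ratio between consecutive scales~\cite{Bal26}.
In a hierarchy of learners, the losses multiply.
Losing a factor $2$ per level and a factor $K$ once gives at best $2^{\Theta(\sqrt{\log n})}$, however $K$ is chosen.
The routine $\Scout$ is what avoids this.
Its run supplies intervals on which the children can be compared, and this allows $\Extract_v$ to recurse only \emph{once} per child.

\section{Competitive analysis}\label{sec:analysis}

In this section, we establish the following guarantee.

\begin{theorem}\label{thm:known}
If $L\ge\opt$, the algorithm with estimate $L$ reaches the wall after at most $n\lambda^{154}/4$ steps in expectation.
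\end{theorem}

We fix a scene with $\opt\le L$, the sequence $\pi$ from Lemma~\ref{lem:steps}, and, until the proof of Theorem~\ref{thm:known}, the shift.
The phrase \emph{with high probability} means with probability $1-e^{-\Omega(\lambda)}$, where the implied constant is absolute.
We use two standard facts, both of which can be found in~\cite{CL06}.
\begin{itemize}
\item \emph{Azuma--Hoeffding.} Suppose that, given the past, each of $X_1,\dots,X_m$ has nonnegative expectation and lies in an interval of length $b$. Then $\Pr[\sum_iX_i<-\eps m]\le e^{-2\eps^2m/b^2}$.
\item \emph{Exponential weights.} For arbitrary losses $\ell_i(a)\in[0,1]$ of $N$ arms, the distributions $P_i(a)\propto\exp(-\eps\sum_{i'<i}\ell_{i'}(a))$ satisfy
\[
\sum_{i=1}^T\sum_aP_i(a)\ell_i(a)\le\min_a\sum_{i=1}^T\ell_i(a)+\frac{\ln N}{\eps}+\frac{\eps T}{8}.
\]
\end{itemize}

\subsection{Charging to the optimal path}

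We give each column a budget that pays for the steps of the algorithm.
Let $\omega:=\lambda^{13}K^4=\lambda^{153}$ and $\pi_n:=\pi_{n-1}$.
For $0\le x<n$, define
\[
w_x:=\omega\Bigl(1+\sum_{i=0}^{d-1}K^i\cdot\mathbf 1[\pi_x\text{ and }\pi_{x+1}\text{ lie in different strips of level }i]\Bigr).
\]
Over the random shift, two rows at distance $\Delta$ are separated at level $i<d$ with probability at most $\Delta/K^i$.
Hence,
\begin{equation}\label{eq:total}
\E_\sigma\Bigl[\sum_xw_x\Bigr]\le\omega(n+2nd)\le3\omega nd.
\end{equation}
For a \emph{horizon} $h\le n$ and columns $x\le x'$, let
\[
W_h(x,x'):=\begin{cases}\sum_{x\le t<x'}w_t&\text{if }x'<h,\\ \infty&\text{otherwise.}\end{cases}
\]
This function is additive: $W_h(x,x'')=W_h(x,x')+W_h(x',x'')$ for $x\le x'\le x''$.
The \emph{weight} $W_h$ of a run, round, block, or interval is obtained by inserting its start and end columns.
We abbreviate $W:=W_n$.
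Our aim is to show that the weight of a run of $\Track_v$ pays for most of its price.

\subsection{Analysis of a block}

Fix a horizon $h$.
Consider a run of $\Block(\cA,\Lambda)$ with arms of price $p$, and condition on everything that happened before it.
Define its \emph{density} as
\[
\mu:=\frac{2}{TB}\sum_{i=1}^T\min\{B,W_h(I_i)/p\}\in[0,2].
\]

\begin{lemma}\label{lem:block}
With high probability, no arm wins the block, and the weight $W_h$ of the block is at least $(\mu-14\eps)\Lambda$.
\end{lemma}

\begin{proof}
By symmetry, the event on which the numbers $G_{i,r}$ are conditioned has probability at least $1/2$.
The conditioning thus at most doubles the failure probability, and we may treat these numbers as independent.

Condition on the batches before $i$, on $r_i$, and on the earlier rounds of batch $i$.
This fixes $P_i$ and the start state of $I_i$.
Let $X_g$ be the column reached after $g$ runs of the arm drawn in round $r_i$, where we imagine these runs continued up to $g=B$.
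Draw another arm $a'\sim P_i$ independently, and let $Y_g$ be the column reached after $g$ runs of its test.
The sequences $X$ and $Y$ are independent and identically distributed, so $\Pr[Y_{g'}\le X_g]+\Pr[Y_g\le X_{g'}]\ge1$ for all $g,g'$.
Since $G_{i,r_i}$ is uniform and independent of both sequences,
\[
\E\Bigl[\sum_aP_i(a)c_i(a)\Bigr]=\E[c_i(a')]=\frac1B\sum_{g,g'=1}^B\Pr[Y_{g'}\le X_g]\ge\frac B2.
\]
By Azuma--Hoeffding, $\sum_i\sum_aP_i(a)c_i(a)/B\ge(1/2-\eps)T$ with high probability.
We have $(\ln N)/\eps+\eps T/8\le2\eps T$.
The bound for exponential weights therefore gives $\sum_ic_i(a)/B\ge(1/2-3\eps)T$ for every arm $a$, that is, no arm wins.

For the second claim, assign to each round the number $\min\{1,W_h(\text{round})/(pB)\}$.
The tests of a batch do not influence its rounds.
Hence, $r_i$ is still uniform after conditioning on the earlier batches and on all rounds of batch $i$.
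The numbers assigned to the rounds $r_i$ add up to $\mu T/2$.
By Azuma--Hoeffding, with high probability the batch averages add up to at least $\mu T/2-\eps T$.
The block then has weight at least $(\mu-2\eps)pRTB/2$, and the claim follows from~\eqref{eq:R} and $\mu\le2$.
\end{proof}

Next, we show that a routine whose runs have large weight wins every block of low density.
We need a slightly more general statement, in which a run may be \emph{marked}, depending on its own outcome and on that of the call to $\Extract$ following it, if there is one.
The \emph{value} of a run of a routine of price $p$ is
\[
\min\{1,W_h(\text{run})/p\}+\mathbf 1[\text{the run is marked}].
\]
For $\delta\in[0,1]$, the routine is \emph{$\delta$-reliable} on a set $Z$ of states if the expected value of a run from any state in $Z$ is at least $1-\delta$.

\begin{lemma}\label{lem:reliable}
Let $a$ be a routine of price $p$ that is fixed before the block and is $\delta$-reliable on $Z$.
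It need not be an arm.
Suppose that $a$ is tested on $I_1,\dots,I_T$, that the strings of the $i$-th test are independent of $I_1,\dots,I_i$ and of the earlier tests, and that all runs of these tests start in $Z$.
Then, with high probability, $a$ wins the block or
\[
\mu+\varphi\ge1-\delta-21\eps,
\]
where $\varphi$ is the fraction of its counted runs that are marked.
\end{lemma}

\begin{proof}
For $i=1,\dots,T$, reveal $I_i$ and then, one by one, the runs of the $i$-th test with their marks.
Call a run \emph{timely} if its start column is at most the end column of $I_i$.
This is known before the run is revealed.
Values lie in $[0,2]$, so by Azuma--Hoeffding, with high probability the total value of the timely runs is at least $1-\delta$ times their number, minus $\eps TB$.

Every counted run is timely, and each test has at most one further timely run.
Let $s$ be the score of $a$.
The counted runs then have total value at least $(1-\delta)sTB/2-\eps TB-2T$.
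On the other hand, the counted runs of the $i$-th test are consecutive and lie within $I_i$.
Apart from marks, they contribute at most $\min\{B,W_h(I_i)/p\}$.
Dividing by $TB/2$ gives
\[
\mu+\varphi s\ge(1-\delta)s-6\eps.
\]
If $a$ does not win, then $s\ge1-6\eps$, and so $\varphi\ge1-\delta-(\mu+6\eps)/(1-6\eps)\ge1-\delta-\mu-21\eps$.
\end{proof}

\subsection{The shortlist is short}

The intervals produced by $\Scout_v$ depend on its sample $U$, so a child outside the sample need not behave like a sampled one.
We get around this by counting the possible lists of intervals.

\begin{lemma}\label{lem:short}
Let $v$ have level at least $1$, and consider a run of $\Scout_v$ from a state with row in the root.
With high probability over the random string of this run, we have $|S|\le k$ for all choices made by the subsequent call to $\Extract_v$.
\end{lemma}

\begin{proof}
Fix the test strings, and consider an arbitrary list $\mathbf I=(I_{q,i})_{q\le Q,\,i\le T}$ of intervals whose states have rows in the root.
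Imagine all tests and calls to $\Extract$ that have a test string being performed on $\mathbf I$.
Let $F(\mathbf I)$ be the set of children $u$ such that $\Scout_u$ wins some block, or a bundle obtained from $\Extract_u$ in some block wins a later one.
This set is determined by $\mathbf I$ and the test strings, and so it does not depend on $U$.

If $|F(\mathbf I)|>k$, then $U$ misses $F(\mathbf I)$ with probability at most $(1-k/K)^M\le e^{-\lambda^6}$.
By Lemma~\ref{lem:steps}\,b), there are $e^{\bigO(\lambda)}$ intervals and hence $e^{\bigO(\lambda QT)}=e^{\bigO(\lambda^5)}$ lists.
Thus, with high probability, $U$ meets every set $F(\mathbf I)$ of size more than $k$.

Now let $\mathbf I$ be the list that the run actually produces.
For $u\in U$, the routine $\Scout_u$ is an arm of every block, and each of its bundles is an arm of every later block.
By Lemma~\ref{lem:block}, with high probability no arm wins any block, so that $U\cap F(\mathbf I)=\emptyset$.
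When both events occur, $|F(\mathbf I)|\le k$.
The lemma follows because $S\subseteq F(\mathbf I)$.
\end{proof}

\subsection{Induction over the levels}

The next lemma is the core of the proof.
Its second part says that whatever $\Scout_v$ lacks in weight is made up for by the probability that $\Extract_v$ finds the right child.
Let $\delta_j:=76j\eps$, and note that $\delta_d\le1/2$.

\begin{lemma}\label{lem:main}
Let $v$ be a strip of level $j$.
Let $z$ be a state whose row is at distance less than $K^{j+2}$ from the lowest row of $v$, and suppose that $x_0:=x(z)<n$ and $\pi_{x_0}\in v$.
\begin{enumerate}[label=\alph*)]
\item A run of $\Track_v$ from $z$ satisfies $\E[\min\{1,W(\mathrm{run})/(\lambda^{12}p_j)\}]\ge1-\delta_j$.
\item A run of $\Scout_v$ from $z$, followed by $\Extract_v$, satisfies
\[
\E[\min\{1,W(\mathrm{run})/p_j\}]+\Pr[H]\ge1-\delta_j.
\]
Here, $H$ is the event that $j\ge1$ and the returned bundle contains $\Track_u$ for the child $u$ with $\pi_{x_0}\in u$.
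\end{enumerate}
\end{lemma}

\begin{proof}
In both parts, the price $\Pi$ of the routine is at most $\lambda^{13}K^{j+2}=\omega K^{j-2}$.
If $j=0$, the approach heads for row $\pi_{x_0}$, and by Lemma~\ref{lem:steps}\,c) it increases the column.
The weight is then at least $\omega\ge\Pi$, which proves both parts.

Let $j\ge1$ and $\delta:=\delta_{j-1}$.
Suppose that the approach, which is deterministic, does not end in the lowest row of $v$.
By Lemma~\ref{lem:steps}\,c), it then reaches the wall or advances by at least $K^{j+2}$ columns, and again the weight is at least $\Pi$.
We may therefore assume that the approach ends in $v$.
All subsequent steps are toward rows of $v$, so all subsequent states lie in
\[
Z:=\{z':y(z')\in v,\ x(z')\ge x_0\}.
\]

Let $u$ be the child of $v$ containing $\pi_{x_0}$.
Let $c$ be the child of $u$ containing $\pi_{x_0}$ if $j\ge2$, and let $c:=u$ if $j=1$.
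We choose as horizon the first column $h>x_0$ such that $h=n$ or $\pi_h\notin c$.
If $h<n$, then $w_{h-1}\ge\omega K^{j-2}\ge\Pi$.
Hence, every run from $z$ satisfies $\min\{1,W/\Pi\}=\min\{1,W_h/\Pi\}$, and we may work with $W_h$.

\medskip\noindent\emph{Reliable routines.}
Call a bundle returned by $\Extract_u$ \emph{good} if $j\ge2$ and it contains $\Track_c$.
Mark a run of $\Scout_u$ if the call following it returns a good bundle, and mark no other runs.
Then $\Scout_u$ is $\delta$-reliable on $Z$, and so is $\Track_c$ if $j\ge2$.
Indeed, a run starting in a column $x\ge h$ has infinite weight.
For a run starting in a column $x\in[x_0,h)$, we have $\pi_x\in c$, and any two rows of $v$ are at distance less than $K^j$.
So the induction hypothesis applies, and $W_h\ge W$.

A good bundle is a block with arm $\Track_c$.
By Lemmas~\ref{lem:block} and~\ref{lem:reliable}, a run of it from $Z$ has, with high probability, density at least $1-\delta-21\eps$ and weight at least $(1-\delta-35\eps)p_{j-1}$.
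Thus, good bundles are $(\delta+36\eps)$-reliable on $Z$.

\medskip\noindent\emph{Poor blocks.}
We return to the run from $z$.
Let $\mu_q$ be the density of block $q$, and let $\varphi_q$ be the fraction of marked runs among the counted runs of $\Scout_u$ on its intervals.
Call block $q$ \emph{poor} if $\mu_q<\theta$, where
\[
\theta:=1-\delta-57\eps.
\]
We apply Lemma~\ref{lem:block} to every block.
We apply Lemma~\ref{lem:reliable} to every block and to each of the following routines: $\Scout_u$, and all good bundles arising from its tests on earlier blocks.
By our convention on test strings, these tests are defined and satisfy the independence assumption whether or not $u\in U$.
There are only $\lambda^{\bigO(1)}$ applications.
Together with Lemma~\ref{lem:short}, they show that the following hold simultaneously with probability at least $1-\eps$ over the random string of the run.
\begin{enumerate}[label=(\roman*),nosep]
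\item No block is won by one of its arms.
\item Each block $q$ has weight at least $(\mu_q-14\eps)(1-3\eps)\Pi/Q$.
\item For each $q$, either $\Scout_u$ wins block $q$, or $\varphi_q\ge\theta-\mu_q$.
\item Each good bundle arising in a block wins every later poor block.
\item In the case of $\Scout_v$, the shortlist has size at most $k$ for all choices of $\Extract_v$.
\end{enumerate}
Fix a random string for which (i)--(v) hold.
It suffices to prove both parts for this string with $1-\delta-75\eps$ on the right-hand side, because the excluded strings lose at most another $\eps$.

\medskip\noindent\emph{Part a).}
In $\Track_v$, the routine $\Scout_u$ is an arm of every block.
If block $q$ is poor, then $\varphi_q>0$ by (i) and (iii).
So a good bundle arises in block $q$ and is an arm of all later blocks.
By (i) and (iv), none of these is poor.
Hence, at most one block is poor, and by (ii) the weight of the run is at least
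\[
(1-\eps)(\theta-14\eps)(1-3\eps)\Pi\ge(1-\delta-75\eps)\Pi.
\]

\medskip\noindent\emph{Part b).}
Suppose that $\Extract_v$ draws a poor block $q$ that is not the last poor block.
If $\Scout_u$ wins block $q$, then $u\in S$.
Otherwise, by (iii), the counted run picked for $u$ is marked with probability at least $\theta-\mu_q$.
In that case, its bundle wins a later block by (iv), and again $u\in S$.
By (v), $u\in S$ implies $H$.
The last poor block is drawn with probability $1/Q=\eps$, so
\[
\Pr[H]\ge\frac1Q\sum_{q=1}^Q\max\{0,\theta-\mu_q\}-\eps.
\]
On the other hand, (ii) gives
\[
\min\{1,W_h(\text{run})/\Pi\}\ge\frac1Q\sum_{q=1}^Q\min\{1,\mu_q\}-17\eps.
\]
Since $\max\{0,\theta-\mu\}+\min\{1,\mu\}\ge\theta$ for every $\mu\ge0$, the two left-hand sides add up to at least $\theta-18\eps=1-\delta-75\eps$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:known}]
Let $\Pi:=\lambda^{12}p_d\le\lambda^{13}K^3(4n+2)$ be the price of $\Track_{\mathrm{root}}$.
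Consider those of its runs that start before the wall.
By Lemma~\ref{lem:main}\,a), each of them satisfies $\E[\min\{1,W/\Pi\}]\ge1/2$, conditioned on the shift and the earlier runs.
The runs are consecutive and at most one of them ends at the wall, so the quantities $\min\{1,W/\Pi\}$ add up to at most $1+\sum_xw_x/\Pi$.
For a fixed shift, the expected number of runs is therefore at most $2+2\sum_xw_x/\Pi$.
By~\eqref{eq:total} and $d\le\lambda/152$, the expected number of steps is at most $2\Pi+6\omega nd\le n\lambda^{154}/4$.
\end{proof}

\subsection{A lower bound}

Theorem~\ref{thm:main} is best possible up to the exponent.
The following proof is a version of the two-subspace recursion of~\cite{KRR94,BKRS00}, and we claim no novelty for it.

\begin{proposition}\label{prop:lower}
Every randomized algorithm for the wall problem has competitive ratio $\Omega(\log n/\log\log n)$.
\end{proposition}

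\begin{proof}
Consider a player on the real line who starts at $0$, receives finite sets called \emph{requests}, and must move to a point of each.
For every $j\ge0$, we construct a number $a_j$ and a random sequence of $n_j$ requests within $[-a_j,a_j]$, ending with $\{0\}$, that has two properties.
First, every online player has expected cost at least $a_j$, even if allowed to quit at any time for a fee of $2a_j$.
Second, the expected offline cost without quitting is at most $72a_j/(j+72)$.
For $j=0$, take $\{1\},\{0\}$ and $a_0=2$.

Given sequence $j$, let $s:=j+72$, $m:=\lceil s^2/9\rceil\le s^2/8$, and $a_{j+1}:=ma_j/2$.
Sequence $j+1$ consists of the request $\{-2a_j,2a_j\}$, then $m$ stages, and then $\{0\}$.
In each stage, a fair coin selects $b\in\{-2a_j,2a_j\}$.
We present an independent copy of sequence $j$, translated by $b$, with the point $-b$ added to every request.

A player who has not quit begins a stage at $b$ with probability $1/2$.
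Moving to $-b$ during the stage then costs at least $2a_j$, so it is no better than quitting the copy.
The actual fee $2a_{j+1}\ge2a_j+ma_j/2$ pays for quitting the current copy and for $a_j/2$ in each remaining stage.
Thus, every stage is charged at least $a_j/2$ in expectation, which gives the first property.
The offline player uses the point $b$ that is selected less often.
By Khintchine's inequality, it is selected at most $m/2-\sqrt{m/8}$ times in expectation.
The expected offline cost divided by $a_{j+1}$ is therefore at most
\[
\frac8m+\frac{72}{s}\Bigl(1-\frac1{\sqrt{2m}}\Bigr)\le\frac{72}{s}-\frac{72}{s^2}\le\frac{72}{s+1}.
\]

Since $n_{j+1}=mn_j+2$, there is $j=\Omega(\log n/\log\log n)$ with $n_j\le n$.
For each $i\le n_j$, fill $(i-1,i)\times(-3a_j,3a_j)$ with a stack of rectangles that touch exactly at the heights in the $i$-th request.
The agent learns nothing about later requests before it first reaches abscissa $i$.
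It does so either at a height in the $i$-th request, or at a height of absolute value at least $3a_j$, which we treat as quitting.
Its expected vertical movement is thus at least $a_j$.
Finally, we stretch the scene vertically until all heights are at least $1$ and the horizontal distance $n$ is negligible.
The competitive ratio is then at least $(j+72)/72$ in the limit.
\end{proof}

\section{Doubling strategy for an unknown optimum}\label{sec:doubling}

It remains to dispense with the estimate $L$.
Algorithm~\ref{alg:doubling} tries increasing estimates and abandons each of them after a fixed number of steps.

\begin{algorithm}[ht]
\caption{\textsc{Adaptive-Track}}\label{alg:doubling}
\small
$L\gets n$\;
\While{the wall has not been reached}{
  execute at most $n\lambda^{154}$ steps of the algorithm with estimate $L$, using fresh randomness\;
  \lIf{the wall has not been reached}{retrace the walk to the origin and set $L\gets2L$}
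}
\end{algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Call an iteration of the loop a \emph{phase}.
A step with estimate $L$ has length $\bigO(L/n)$, so the phase with estimate $L$ costs $\bigO(L\lambda^{154})$, including the return.
Since $\opt\ge n$, the first estimate $L^*\ge\opt$ satisfies $L^*<2\,\opt$.
The phases with smaller estimates cost $\bigO(L^*\lambda^{154})$ in total.

By Theorem~\ref{thm:known} and Markov's inequality, each phase with $L\ge L^*$ fails with probability at most $1/4$, independently of the earlier phases.
The estimate $2^iL^*$ is therefore used with probability at most $4^{-i}$.
The expected length of the walk is at most
\[
\bigO\Bigl(L^*\lambda^{154}\sum_{i\ge0}2^i4^{-i}\Bigr)=\bigO(\log^{154}n)\cdot\opt.\qedhere
\]
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{ALNS17} A.~Agarwal, H.~Luo, B.~Neyshabur, and R.~E. Schapire. Corralling a band of bandit algorithms. In \emph{COLT}, 2017.

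\bibitem{AK08} B.~Awerbuch and R.~Kleinberg. Online linear optimization and adaptive routing. \emph{J. Comput. Syst. Sci.}, 74, 2008.

\bibitem{Bal26} J.~Balig\'acs. Sublogarithmic online graph exploration. arXiv:2611.14827, 2026.

\bibitem{BCZ26} J.~Balig\'acs, C.~Coester, and M.~Zbysi\'nski. Constant-competitive online graph exploration. arXiv:2612.00170, 2026.

\bibitem{BBFY94} E.~Bar-Eli, P.~Berman, A.~Fiat, and P.~Yan. Online navigation in a room. \emph{J. Algorithms}, 17, 1994.

\bibitem{Bar96} Y.~Bartal. Probabilistic approximation of metric spaces and its algorithmic applications. In \emph{FOCS}, 1996.

\bibitem{BBBT97} Y.~Bartal, A.~Blum, C.~Burch, and A.~Tomkins. A polylog$(n)$-competitive algorithm for metrical task systems. In \emph{STOC}, 1997.

\bibitem{BBFKRS96} P.~Berman, A.~Blum, A.~Fiat, H.~Karloff, A.~Ros\'en, and M.~Saks. Randomized robot navigation algorithms. In \emph{SODA}, 1996.

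\bibitem{BK94} P.~Berman and M.~Karpinski. Randomized navigation to a wall through convex obstacles. CS-Report 85118, University of Bonn, 1994.

\bibitem{BC00} A.~Blum and P.~Chalasani. An online algorithm for improving performance in navigation. \emph{SIAM J. Comput.}, 29, 2000.

\bibitem{BKRS00} A.~Blum, H.~Karloff, Y.~Rabani, and M.~Saks. A decomposition theorem for task systems and bounds for randomized server problems. \emph{SIAM J. Comput.}, 30, 2000.

\bibitem{BRS97} A.~Blum, P.~Raghavan, and B.~Schieber. Navigating in unfamiliar geometric terrain. \emph{SIAM J. Comput.}, 26, 1997. Preliminary version in \emph{STOC}, 1991.

\bibitem{BEHW87} A.~Blumer, A.~Ehrenfeucht, D.~Haussler, and M.~K. Warmuth. Occam's razor. \emph{Inf. Process. Lett.}, 24, 1987.

\bibitem{BCR22} S.~Bubeck, C.~Coester, and Y.~Rabani. Shortest paths without a map, but with an entropic regularizer. In \emph{FOCS}, 2022.

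\bibitem{BCLL21} S.~Bubeck, M.~B. Cohen, J.~R. Lee, and Y.~T. Lee. Metrical task systems on trees via mirror descent and unfair gluing. \emph{SIAM J. Comput.}, 50, 2021.

\bibitem{CL06} N.~Cesa-Bianchi and G.~Lugosi. \emph{Prediction, Learning, and Games}. Cambridge University Press, 2006.

\bibitem{CLS05} N.~Cesa-Bianchi, G.~Lugosi, and G.~Stoltz. Minimizing regret with label efficient prediction. \emph{IEEE Trans. Inf. Theory}, 51, 2005.

\bibitem{KP94} B.~Kalyanasundaram and K.~R. Pruhs. Constructing competitive tours from local information. \emph{Theor. Comput. Sci.}, 130, 1994.

\bibitem{KRR94} H.~Karloff, Y.~Rabani, and Y.~Ravid. Lower bounds for randomized $k$-server and motion-planning algorithms. \emph{SIAM J. Comput.}, 23, 1994.

\bibitem{Kli26} M.~Klimm. A sublogarithmic competitive algorithm for online graph exploration. arXiv:2611.14755, 2026.

\bibitem{KLM17} T.~Koren, R.~Livni, and Y.~Mansour. Bandits with movement costs and adaptive pricing. In \emph{COLT}, 2017.

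\bibitem{PY91} C.~H. Papadimitriou and M.~Yannakakis. Shortest paths without a map. \emph{Theor. Comput. Sci.}, 84, 1991.

\end{thebibliography}

\end{document}
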